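\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bt}{{\bf t}}
\newcommand{\oK}{\overline{K}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\begin{document}
\begin{center}
{\bf \large A Hilbert irreducibility theorem for orbits of\\ polynomial automorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Hilbert's irreducibility theorem says that an irreducible polynomial has many irreducible specialisations. We ask whether they can be found along a given orbit of a polynomial automorphism, and we answer this for the affine plane over any finitely generated field of characteristic $0$. An infinite orbit is a thin set exactly when the iterates of the automorphism have bounded degree. In all other cases, a given thin set contains only $O(\log N)$ of the first $N$ points of the orbit. We deduce this from an exponential lower bound for the degrees of fields generated by values of an algebraic function along the orbit. This bound holds for H\'enon maps in every dimension.
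\end{abstract}
Key words: Hilbert irreducibility, thin sets, H\'enon maps, nonlinear recurrences\\
Primary classification: 12E25\\
Secondary classification: 14R10, 37P05, 11B37

\section{Introduction}
Throughout, $K$ is a finitely generated extension of $\QQ$ and $\bx=(x_1,\ldots,x_r)$. We begin with a classical result.

\begin{thm} (Hilbert) Let $F\in K[\bx,T]$ be irreducible in $K(\bx)[T]$. Then the points $\bq\in K^r$ for which $F(\bq,T)$ is irreducible over $K$ are Zariski dense.
\end{thm}

The exceptional points form a thin set in the following sense \cite[Chapter 3]{Se}.

\begin{defn} A subset of $K^r$ is \emph{thin} if it lies in a finite union of sets $\pi(Y(K))$. Here $Y$ is an irreducible variety over $K$, and $\pi:Y\to\bA^r_K$ is a morphism which is either not dominant, or dominant and generically finite of degree at least $2$.
\end{defn}

Hilbert's theorem therefore remains true with $\bq$ restricted to any set that is not thin. It is natural to ask when the orbit of a point under an automorphism is such a set. Orbits are usually far too sparse for the standard counting arguments to apply.

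For linear automorphisms this question contains Pisot's conjecture on linear recurrences all of whose terms are $d$-th powers, which was proved by Zannier \cite{Z1}. Earlier results assumed a dominant root; see Corvaja and Zannier \cite{CZ}. The general linear case was settled in \cite{FZ}, and can be stated as follows.

\begin{thm} (Ferretti-Zannier) Let $K$ be a number field, let $G$ be $\mathbb{G}_m^r$ or $\mathbb{G}_a\times\mathbb{G}_m^r$, and let $\Gamma\subseteq G(K)$ be a Zariski dense cyclic group. Then $\Gamma$ is not contained in a finite union of sets $\pi(Y(K))$ with $Y$ normal and irreducible and $\pi:Y\to G$ finite, surjective and ramified.
\end{thm}

This has been extended to other algebraic groups \cite{Co}, \cite{Z2}, \cite{CDJLZ}. For rational functions of one variable, Cahn, Jones and Spear \cite{CJS} conjectured a description of the times at which an orbit visits a thin set. Their problem was treated by Pakovich \cite{Pa} and by Hyde and Zieve \cite{Hy}, using Faltings's theorem.

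These arguments need either a group law or a curve. To our knowledge, the question has remained open for the basic nonlinear automorphisms in dimension two, such as $(x,y)\mapsto(y,y^2+x)$. Our main result settles it for all automorphisms of the plane.

\begin{thm}\label{thm:plane} Let $\sigma$ be an automorphism of $\bA^2_K$, and let $\bq\in K^2$ be a point which is not periodic under $\sigma$.
\begin{enumerate}
\item If the degrees of the iterates of $\sigma$ are bounded, then the orbit of $\bq$ is thin.
\item If they are unbounded, then for every thin set $\Omega\subseteq K^2$,
$$\#\{0\le n\le N~|~\sigma^n(\bq)\in\Omega\}\ =\ O(\log N).$$
In particular, the orbit of $\bq$ is not thin.
\end{enumerate}
\end{thm}

The second part comes from a stronger statement, valid in every dimension for the following maps.

\begin{defn} Let $r\ge2$. A \emph{H\'enon map} of $\bA^r_K$ is a composition of one or more automorphisms of the form
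\begin{equation}\label{eq:factor}
(x_1,\ldots,x_r)\ \mapsto\ \big(x_2,\ldots,x_r,\ ax_r^{\delta}+Q(x_2,\ldots,x_r)+bx_1\big),
\end{equation}
where $a,b\in K^{\times}$, $\delta\ge2$, and $Q$ has total degree less than $\delta$.
\end{defn}

\begin{thm}\label{thm:degree} Let $\sigma$ be a H\'enon map of $\bA^r_K$ and let $\bq\in K^r$ be non-periodic. Let $F\in K[\bx,T]$ be absolutely irreducible, and monic of degree at least $2$ in $T$. Then there are constants $c,\varepsilon>0$ and $\gamma>1$ with the following property. If $n\ge1$, if $J$ is a set of integers in $[n,(1+\varepsilon)n]$, and if $\beta_j\in\oK$ is a root of $F(\sigma^j(\bq),T)$ for each $j\in J$, then
$$[K(\beta_j:j\in J):K]\ \ge\ c\,\gamma^{\#J}.$$
\end{thm}

\begin{cor}\label{cor:main} Let $\sigma$ and $\bq$ be as in Theorem \ref{thm:degree}.
\begin{enumerate}
\item A thin subset of $K^r$ contains $\sigma^n(\bq)$ for only $O(\log N)$ values of $n\in[0,N]$.
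\item If $G\in K[\bx,T]$ is irreducible in $K(\bx)[T]$, then $G(\sigma^n(\bq),T)$ is irreducible over $K$ for all but $O(\log N)$ values of $n\in[0,N]$.
\item If $g\in K[\bx]$ is not an $m$-th power in $K[\bx]$, then $g(\sigma^n(\bq))$ is an $m$-th power in $K$ for only $O(\log N)$ values of $n\in[0,N]$.
\item For $F$ and roots $\beta_n$ as in Theorem \ref{thm:degree}, the degree of $K(\beta_1,\ldots,\beta_N)$ over $K$ grows exponentially in $N$. The number of distinct fields among $K(\beta_1),\ldots,K(\beta_N)$ is at least a positive constant times $N$.
\end{enumerate}
\end{cor}

Part 3 is a nonlinear version of Pisot's conjecture. Both bounds in part 4 have the best possible order of growth. They may be compared with the bound $\exp(cN/\log N)$ of Dvornicich and Zannier \cite{DZ} for the values of an algebraic function at $1,\ldots,N$. We do not prove that the exceptional sets are finite; see \S\ref{sec:end}.

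In \S\ref{sec:thin} we describe thin sets by polynomials. In \S\ref{sec:spec} we reduce to number fields, using the $p$-adic interpolation of orbits due to Bell \cite{Be}. The main argument is in \S\ref{sec:nf}. At some place, the orbit converges very quickly to a fixed point at infinity. The roots $\beta_j$ are then the values, at a single point, of algebraic functions which all expand in the same power series ring. These functions ramify along different hypersurfaces, so their products are linearly independent. Some linear combination of the products therefore vanishes to very high order, and we apply Liouville's inequality to its value.

This is a form of Runge's method, whose use for Hilbert's theorem is well established; see, for example, D\`ebes \cite{De}. The principle that approximation improves on a cover of large degree is familiar from Siegel's theorem, and was developed in higher dimension by McKinnon and Roth \cite{MR}. Here the covers are supplied by the dynamics. The dynamics also supplies the estimate, Lemma \ref{lem:zero}, which shows that the value is not zero.

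\section{The polynomial form of thinness}\label{sec:thin}
For $F\in K[\bx,T]$, let $\Omega_F$ be the set of $\bq\in K^r$ such that $F(\bq,T)$ has a root in $K$. The following fact is standard.

\begin{lem}\label{lem:thin} Every thin subset of $K^r$ lies in a finite union of sets $\Omega_F$, where each $F$ is absolutely irreducible, and monic of degree at least $2$ in $T$.
\end{lem}
{\bf Proof.} First consider the zero set of a nonzero polynomial $g$. Choose $\lambda\in K[\bx]$ of degree $1$ not dividing $g$. Then $F=T^2-\lambda g$ is absolutely irreducible, and $\Omega_F$ contains the zeros of $g$ in $K^r$. Hence we may ignore sets which are not Zariski dense.

Now let $\pi:Y\to\bA^r_K$ be dominant and generically finite of degree at least $2$. If $Y$ is not geometrically irreducible, then $Y(K)$ is not dense in $Y$. Otherwise, choose a generator $y$ of $K(Y)$ over $K(\bx)$ which is integral over $K[\bx]$. Its minimal polynomial $F$ has the required form. Every point of $Y(K)$ at which $y$ is regular maps into $\Omega_F$. \qed

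\section{Specialising to a number field}\label{sec:spec}
We need a specialisation under which the orbit stays infinite. We use three known results.
\begin{enumerate}
\item[(a)] A finitely generated domain of characteristic $0$ embeds in $\ZZ_p$ for infinitely many primes $p$ (Lech and Cassels; see \cite[Chapter 5]{Ca}).
\item[(b)] Let $p\ge5$, let $\phi$ be a polynomial self-map of $\bA^r$ with coefficients in $\ZZ_p$, and let ${\bf u}\in\ZZ_p^r$. Suppose that, modulo $p$, the map $\phi$ fixes ${\bf u}$ and its Jacobian matrix at ${\bf u}$ is the identity. Then the coordinates of $\phi^n({\bf u})$ are given by power series in $n$ which converge on $\ZZ_p$ (Bell \cite{Be}).
\item[(c)] A nonzero power series converging on $\ZZ_p$ has finitely many zeros there (Strassman; see \cite[Chapter 4]{Ca}).
\end{enumerate}

\begin{lem}\label{lem:spec} Let $R$ be a finitely generated domain of characteristic $0$, let $\sigma$ be an automorphism of $\bA^r_R$, and let $\bq\in R^r$ be non-periodic. Then there is a homomorphism $\chi:R\to\overline{\QQ}$ such that $\chi(\bq)$ is not periodic under $\chi(\sigma)$.
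\end{lem}
{\bf Proof.} Choose an embedding $\iota:R\to\ZZ_p$ with $p\ge5$, and put $M=(p^r)!\cdot\#{\rm GL}_r(\mathbb{F}_p)$. If $\phi$ is any automorphism of $\bA^r_{\ZZ_p}$, the chain rule shows that $\phi^M$ satisfies the hypotheses of (b) at every point. By (c), every periodic point of $\phi$ in $\ZZ_p^r$ is fixed by $\phi^M$.

Let $\theta\in R$ be a nonzero coordinate of $\sigma^M(\bq)-\bq$. Since $\iota$ is injective, it is a smooth $\QQ_p$-point of ${\rm Spec}(R\otimes\QQ)$. Choose a map to affine space, defined over $\QQ$, which is \'etale at this point. It is a local homeomorphism on $\QQ_p$-points. Taking preimages of rational points, we see that $\iota$ is a limit of homomorphisms $\chi:R\to\QQ_p$ with algebraic image. If $\chi$ is close enough to $\iota$, then $\chi(R)\subseteq\ZZ_p$ and $\chi(\theta)\ne0$. By the first paragraph, $\chi(\bq)$ is not periodic. \qed

\begin{lem}\label{lem:reduce} If Theorem \ref{thm:degree} holds for number fields, then it holds in general.
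\end{lem}
{\bf Proof.} Choose a finitely generated ring $R$ with fraction field $K$ which contains the coordinates of $\bq$, the coefficients of $F$ and of the factors (\ref{eq:factor}) of $\sigma$, and the inverses of their coefficients $a$ and $b$. After inverting one more element we may assume that $R$ is integrally closed. By the Bertini-Noether theorem \cite[Proposition 9.4.3]{FJ}, we may likewise assume that $F$ stays absolutely irreducible under every homomorphism from $R$ to a field.

Take $\chi$ as in Lemma \ref{lem:spec}, and let $K_0$ be the fraction field of $\chi(R)$. The specialised data satisfy the hypotheses of Theorem \ref{thm:degree} over the number field $K_0$.

Given the roots $\beta_j$, let $D=[K(\beta_j:j\in J):K]$. Extend $\chi$ to the integral extension $R'=R[\beta_j:j\in J]$. Every element of $R'$ satisfies a monic equation of degree at most $D$ over $R$. The field $K_0(\chi(\beta_j):j\in J)$ is generated over $K_0$ by a single integer combination of the $\chi(\beta_j)$, so its degree is at most $D$. The lower bound over $K_0$ therefore gives the same bound for $D$. \qed

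\section{Proofs over number fields}\label{sec:nf}
In this section $K$ is a number field, and $\sigma$, $\bq$, $F$ are as in Theorem \ref{thm:degree}. We write $\bq_n=\sigma^n(\bq)$, and $h$ denotes the absolute logarithmic height on affine space. The letter $C$ denotes constants greater than $1$, which may change from line to line and depend only on $K,\sigma,\bq,F$. We shall prove the following.

\begin{prop}\label{prop:main} There are positive constants $j_0,C_0,c_0$ with the following property. Let $0\le j_1<\cdots<j_k\le\ell$ be integers whose consecutive differences are at least $j_0$, and let $n\ge C_0(\ell+1)$. If $\beta_i$ is a root of $F(\bq_{n+j_i},T)$ for $1\le i\le k$, then
$$[K(\beta_1,\ldots,\beta_k):K]\ \ge\ c_0\,2^{k/r}.$$
\end{prop}

Enlarging $K$ can only lower this degree, so we are free to replace $K$ by a fixed finite extension.

Suppose that $\sigma$ has $s$ factors of the form (\ref{eq:factor}). Applying these repeatedly, in order, extends $x_1,\ldots,x_r$ to a sequence of polynomials satisfying
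\begin{equation}\label{eq:rec}
x_{i+1}\ =\ a_ix_i^{d_i}+Q_i(x_{i-r+2},\ldots,x_i)+b_ix_{i-r+1}.
\end{equation}
Here $a_i,b_i,d_i,Q_i$ are periodic in $i$ with period $s$. Since $b_i\ne0$, the recurrence defines $x_i\in K[\bx]$ for all $i\in\ZZ$, and we have $x_i\circ\sigma=x_{i+s}$. Put $d=d_1\cdots d_s$.

Call a polynomial \emph{pure} if its homogeneous part of highest degree is a nonzero constant times a power of $x_r$. Define $w_r=1$ and $w_{i+1}=d_iw_i$ for $i\ge r$. By induction, $x_i$ is pure of degree $w_i$ for all $i\ge r$. In particular,
\begin{equation}\label{eq:top}
x_r\circ\sigma\ \mbox{is pure of degree}\ d,\qquad \deg(x_i\circ\sigma)<d\quad(1\le i<r).
\end{equation}

The first lemma says that every nonzero polynomial quickly becomes pure. In the plane, this reflects the invariant valuation at infinity studied by Favre and Jonsson \cite{FaJ}. Reduced monomials like those in the proof were used by Bousch \cite{Bo}.

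\begin{lem}\label{lem:pure} Let $g\in\oK[\bx]$ be nonzero, of degree at most $D$, where $D\ge2$. Then $g\circ\sigma^j$ is pure for all $j\ge C\log D$. If $g$ is not constant, then $\deg(g\circ\sigma^j)\to\infty$.
\end{lem}
{\bf Proof.} Choose $\theta>1$ such that $(d_i-1)\theta^{r-1}\le d_i$ for all $i$. Give a formal monomial $\prod_{i\in\ZZ}x_i^{m_i}$ the \emph{length} $\sum m_i$ and the \emph{cost} $\sum m_i\theta^{|i|}$. Call it \emph{reduced} if $m_i<d_i$ for all $i$.

By (\ref{eq:rec}), we can replace $x_i^{d_i}$ by a linear combination of monomials of length at most $d_i-1$ in the $x_{i'}$ with $|i'-i|\le r-1$. This lowers the length and does not raise the cost. After finitely many replacements, $g$ is a nontrivial linear combination of distinct reduced monomials, each of cost at most $D\theta^r$. Hence every index which occurs satisfies $|i|\le r+\log D/\log\theta$.

Composing with $\sigma^j$ adds $js$ to each index and keeps the monomials reduced. If $js\ge2r+\log D/\log\theta$, then all the new indices are at least $r$. A reduced monomial in such variables is pure of degree $\sum m_iw_i$. Distinct reduced monomials have distinct degrees, by the uniqueness of mixed radix expansions. Thus $g\circ\sigma^j$ is pure.

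Finally, (\ref{eq:top}) shows that composing a pure polynomial with $\sigma$ multiplies its degree by $d$. This gives the last assertion. \qed

The next lemma is the usual escape estimate for H\'enon maps; compare \cite{Si}. Write $\bq_n=(q_{n,1},\ldots,q_{n,r})$.

\begin{lem}\label{lem:escape} We have $h(\bq_n)\le Cd^n$ for $n\ge0$. There are a place $v$ of $K$ and a number $\kappa_0>0$ such that, for all large $n$,
$$\max\big(1,|q_{n,1}|_v,\ldots,|q_{n,r-1}|_v\big)\ \le\ \exp(-\kappa_0d^n)\,|q_{n,r}|_v.$$
\end{lem}
{\bf Proof.} The first assertion follows from $h(\bq_{n+1})\le d\,h(\bq_n)+C$.

Put $u_i=x_i(\bq)$ for $i\ge1$. These numbers are integral outside a fixed finite set of places. If they were bounded at every place, they would take finitely many values, and $\bq$ would be periodic. So they are unbounded at some place $v$.

By (\ref{eq:rec}), there are constants $0<\lambda\le1$ and $A\ge2/\lambda$ such that, for $i\ge r$,
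$$|u_i|_v\ge\max(A,|u_1|_v,\ldots,|u_{i-1}|_v)\quad\Longrightarrow\quad
|u_{i+1}|_v\ge\lambda|u_i|_v^{d_i}\ge|u_i|_v^{3/2}.$$
The condition on the left holds for some $i\ge r$, and hence for all larger $i$. For these $i$ we have $\lambda|u_{i+1}|_v\ge(\lambda|u_i|_v)^{d_i}$. It follows that $\log|u_i|_v$ is at least a positive constant times $w_i$. Also $|u_{i'}|_v\le|u_i|_v^{2/3}$ whenever $i$ is large and $1\le i'<i$. Now take $i=r+ns$, so that $u_i=q_{n,r}$ and $w_i=d^n$. \qed

We next expand the roots of $F$ at infinity. Let $m$ be the degree of $F$ in $T$, and let $\Delta\in K[\bx]$ be its discriminant. Replacing $F$ by $F(\sigma^j(\bx),T)$ and $\bq$ by $\sigma^{-j}(\bq)$ leaves the polynomials $F(\bq_n,T)$ unchanged. By Lemma \ref{lem:pure}, we may therefore assume that $\Delta$ is pure. We use two classical results.
\begin{enumerate}
\item[(d)] If a monic polynomial over $\oK[[z_1,\ldots,z_r]]$ has discriminant equal to a unit times a power of $z_r$, then its roots lie in $\oK[[z_1,\ldots,z_{r-1},z_r^{1/e}]]$ for some $e\ge2$ (Abhyankar-Jung; see \cite{PR}).
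\item[(e)] An algebraic power series $\sum f_\alpha\bt^\alpha$ over $\overline{\QQ}$ has coefficients in a number field, and converges near $0$ under every complex embedding. Moreover, there is a positive integer $A$ such that every $A^{1+|\alpha|}f_\alpha$ is an algebraic integer (Eisenstein; for several variables see \cite{Sa}).
\end{enumerate}

Choose an integer $\mu\ge1$ such that the coefficient of $T^{m-i}$ in $F$ has degree at most $i\mu$ for each $i$. Since $\Delta$ is pure, (d) applies to the polynomial
$$z_r^{m\mu}\,F\big(z_1/z_r,\ldots,z_{r-1}/z_r,\ 1/z_r,\ T/z_r^{\mu}\big).$$
With the resulting $e$, take variables $\bt=(t_1,\ldots,t_{r-1},\tau)$, and embed $K[\bx]$ in $K[[\bt]][\tau^{-1}]$ by
\begin{equation}\label{eq:subst}
x_i=t_i\tau^{-e}\quad(1\le i<r),\qquad x_r=\tau^{-e}.
\end{equation}
After enlarging $K$, we obtain algebraic power series $\eta_1,\ldots,\eta_m\in K[[\bt]]$ such that
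\begin{equation}\label{eq:split}
F(\bx,T)\ =\ \prod_{\nu=1}^m\big(T-\tau^{-e\mu}\eta_\nu\big).
\end{equation}
A polynomial $g$ of degree $D$ has a pole of order exactly $eD$ in $\tau$. If $g$ is pure, then $\tau^{eD}g$ has nonzero constant term.

By (\ref{eq:top}), we have $x_r\circ\sigma=\tau^{-ed}U$ and $x_i\circ\sigma=\tau^{-e(d-1)}V_i$ for $1\le i<r$, where $U,V_i\in K[\bt]$ and $U(0)\ne0$. Enlarging $K$ again, choose $W\in K[[\bt]]$ with $W^e=U^{-1}$, and put
$$\psi(\bt)\ =\ \big(\tau^eV_1/U,\ \ldots,\ \tau^eV_{r-1}/U,\ \tau^dW\big).$$
Composition with $\psi$ is an endomorphism of $K[[\bt]][\tau^{-1}]$, and on $K[\bx]$ it agrees with composition with $\sigma$. The components of $\psi$ vanish to order at least $2$ at the origin.

For each place $w$ of $K$, normalise $|\cdot|_w$ to extend a standard absolute value of $\QQ$. Let $\mathbb{C}_w$ be the completed algebraic closure of $K_w$, and let $|\bt|_w$ denote the maximum norm on $\mathbb{C}_w^r$. By (e), there are numbers $0<\rho_w\le1\le B_w$, equal to $1$ for all but finitely many $w$, such that on the polydisc $|\bt|_w<\rho_w$:
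\begin{itemize}
\item the series $\eta_\nu$, $W$ and $W^{-1}$ converge and are bounded by $B_w$;
\item the map $\psi$ converges and takes the polydisc into itself.
\end{itemize}
Indeed, at almost all places these series have integral coefficients. At the remaining places, any sufficiently small $\rho_w$ will do.

Write $\|f\|_w$ for the supremum of $|f|_w$ on this polydisc. Then $\|f\circ\psi\|_w\le\|f\|_w$. By induction on $j$,
\begin{equation}\label{eq:Wj}
\tau\circ\psi^j=\tau^{d^j}W_j,\qquad W_j\in K[[\bt]]^{\times},\qquad \|W_j^{\pm1}\|_w\le B_w^{d^j}.
\end{equation}
For a finite family of series $f_i\in K[[\bt]]$, converging on all these polydiscs, define
$$\size(f_i)\ =\ \sum_w\frac{[K_w:\QQ_w]}{[K:\QQ]}\ \log\max\big(1,\max_i\|f_i\|_w\big).$$
We shall use Cauchy's inequality $|f_\alpha|_w\le\|f\|_w\rho_w^{-|\alpha|}$. We also use Schwarz's lemma: if $f$ vanishes to order at least $H$ at the origin, then $|f(\bt)|_w\le\|f\|_w(|\bt|_w/\rho_w)^H$.

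Let $v$ be as in Lemma \ref{lem:escape}, and fix a $K$-embedding of $\oK$ in $\mathbb{C}_v$. For large $n$, choose a point $\bt^{(n)}\in\mathbb{C}_v^r$, with last coordinate $\tau_n\ne0$, which is sent to $\bq_n$ by (\ref{eq:subst}). Lemma \ref{lem:escape} gives $\kappa>0$ such that, for all large $n$,
\begin{equation}\label{eq:close}
|\bt^{(n)}|_v\le\rho_v\exp(-\kappa d^n),\qquad |\tau_n|_v^{-1}\le\exp(Cd^n).
\end{equation}

\begin{lem}\label{lem:zero} Let $g\in K[\bx]$ be nonzero and let $E\ge2$ be an integer. Suppose that $\tau^Eg$ lies in $K[[\bt]]$ and has size at most $E$. Then $g(\bq_n)\ne0$ for all $n\ge C\log E$.
\end{lem}
{\bf Proof.} We have $\deg g\le E$. By Lemma \ref{lem:pure}, there is $j$ with $0\le j\le C\log E$ such that $g\circ\sigma^j$ is pure. Hence
$$\big((\tau^Eg)\circ\psi^j\big)\,W_j^{-E}\ =\ \tau^{Ed^j}(g\circ\sigma^j)\ =\ \tau^af,$$
where $0\le a\le Ed^j$, $f\in K[\bt]$ and $f(0)\ne0$. By (\ref{eq:Wj}) and Schwarz's lemma in the variable $\tau$,
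$$\|f\|_w\ \le\ \|\tau^Eg\|_w\,(B_w/\rho_w)^{Ed^j}.$$
Thus $\size(f)\le CEd^j$. This bounds both $\log\|f\|_v$ and $h(f(0))$ by $CEd^j$. The product formula then gives $|f(0)|_v\ge\exp(-CEd^j)$. On the other hand, when $n-j$ is large, (\ref{eq:close}) and Schwarz's lemma give
$$|f(\bt^{(n-j)})-f(0)|_v\ \le\ 2\exp\big(CEd^j-\kappa d^{n-j}\big).$$
If $n\ge C\log E$, with $C$ large enough, this is less than $|f(0)|_v$. Then $f(\bt^{(n-j)})\ne0$, and so $g(\bq_n)=(g\circ\sigma^j)(\bq_{n-j})\ne0$. \qed

\begin{lem}\label{lem:indep} There is a constant $j_0$ with the following property. Let $j_1<\cdots<j_k$ have consecutive differences at least $j_0$, and let $y_i$ be a root of $F(\sigma^{j_i}(\bx),T)$ in some fixed extension of $\oK(\bx)$. Then the $2^k$ products $y^S=\prod_{i\in S}y_i$, with $S\subseteq\{1,\ldots,k\}$, are linearly independent over $\oK(\bx)$.
\end{lem}
{\bf Proof.} The polynomial $F$ defines a field extension of $\oK(\bx)$ of degree $m\ge2$. Affine space over $\oK$ is simply connected. By purity of the branch locus, some irreducible polynomial $P\in\oK[\bx]$ therefore ramifies in this extension. By Lemma \ref{lem:pure}, we can choose $j_0$ so that $\deg(P\circ\sigma^j)>\deg\Delta$ for all $j\ge j_0$.

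The irreducible polynomial $P\circ\sigma^{j_i}$ ramifies in $\oK(\bx)(y_i)$. For $i'<i$ it does not divide $\Delta\circ\sigma^{j_{i'}}$, since $P\circ\sigma^{j_i-j_{i'}}$ does not divide $\Delta$. So it is unramified in each $\oK(\bx)(y_{i'})$ with $i'<i$, and hence in their compositum. Thus
$$y_i\notin\oK(\bx)(y_1,\ldots,y_{i-1}).$$
A linear relation among the $y^S$ has the form $A+By_k=0$, where $A$ and $B$ involve only $y_1,\ldots,y_{k-1}$. We conclude that $A=B=0$, and the lemma follows by induction on $k$. \qed

\noindent{\bf Proof of Proposition \ref{prop:main}.} Take $j_0$ from Lemma \ref{lem:indep}. By choosing $c_0\le1/(2r)$, we may assume that $2^{k/r}\ge2r$. Put $L=K(\beta_1,\ldots,\beta_k)$ and
$$D=kd^{\ell},\qquad M=e(1+\mu)D,\qquad H=\lfloor2^{k/r}D/r\rfloor.$$
Since $k\le\ell+1$, each of $D$, $M$, $H$ and $m^k$ is at most $C^{\ell+1}$. We take $C_0$ large enough that (\ref{eq:close}) holds, and we shall enlarge it twice below.

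For $1\le i\le k$ and $1\le\nu\le m$, let
$$y_{i,\nu}\ =\ (\tau^{-e\mu}\eta_\nu)\circ\psi^{j_i}\ =\ \tau^{-e\mu d^{j_i}}\,W_{j_i}^{-e\mu}\,(\eta_\nu\circ\psi^{j_i}).$$
By (\ref{eq:split}), we have $F(\sigma^{j_i}(\bx),T)=\prod_\nu(T-y_{i,\nu})$. Evaluating at $\bt^{(n)}$ shows that one of these roots, which we call $y_i$, takes the value $\beta_i$ there.

Let $\alpha$ be a multi-index with $|\alpha|\le D$, let $S\subseteq\{1,\ldots,k\}$, and let $\boldsymbol\nu\in\{1,\ldots,m\}^k$. Then $\tau^{eD}\bx^\alpha$ is a monomial in $\bt$. Using (\ref{eq:Wj}), we get
\begin{equation}\label{eq:basic}
\tau^M\bx^\alpha\prod_{i\in S}y_{i,\nu_i}\in K[[\bt]],\qquad
\Big\|\tau^M\bx^\alpha\prod_{i\in S}y_{i,\nu_i}\Big\|_w\le B_w^M.
\end{equation}

\emph{The auxiliary function.} We look for
$$\Phi\ =\ \sum_{|\alpha|\le D}\ \sum_S A_{\alpha,S}\,\bx^\alpha y^S,\qquad A_{\alpha,S}\in K,$$
such that $\tau^M\Phi$ vanishes to order at least $H$ at the origin. This imposes at most $H^r$ homogeneous linear conditions. The number of unknowns is
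$$2^k\binom{D+r}{r}\ >\ \frac{2^kD^r}{r!}\ \ge\ H^r.$$
By Cramer's rule, there is a nonzero solution whose nonzero entries are, up to sign, minors of the matrix of the system. By (\ref{eq:basic}) and Cauchy's inequality, the entries of this matrix have $w$-adic absolute value at most $B_w^M\rho_w^{-H}$. The solution therefore satisfies
\begin{equation}\label{eq:hA}
h\big((A_{\alpha,S})\big)\ \le\ CH^r(M+H)+\log\big((H^r)!\big)\ \le\ C^{\ell+1}.
\end{equation}
By Lemma \ref{lem:indep}, $\Phi\ne0$.

Let $\Phi_{\boldsymbol\nu}$ be obtained from the formula for $\Phi$ by replacing each $y_i$ with $y_{i,\nu_i}$. Thus $\Phi$ is one of the $\Phi_{\boldsymbol\nu}$. From (\ref{eq:basic}) and (\ref{eq:hA}), the whole family satisfies
\begin{equation}\label{eq:sizePhi}
\size(\tau^M\Phi_{\boldsymbol\nu})\ \le\ C^{\ell+1}.
\end{equation}
Define
$$\xi\ =\ \Phi(\bt^{(n)})\ =\ \sum_{\alpha,S}A_{\alpha,S}\,\bq_n^\alpha\prod_{i\in S}\beta_i\ \in\ L.$$

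\emph{The number $\xi$ is not zero.} Consider
$$G(Z)\ =\ \prod_{\boldsymbol\nu}(Z-\Phi_{\boldsymbol\nu}).$$
For each $i$, its coefficients are symmetric in $y_{i,1},\ldots,y_{i,m}$. Since $F$ is monic, they lie in $K[\bx]$. Write $G(Z)=Z^b\big(g+ZG_1(Z)\big)$, with $0\ne g\in K[\bx]$ and $G_1\in K[\bx][Z]$. As $\Phi$ is a nonzero root of $G$ in an integral domain,
\begin{equation}\label{eq:norm}
g\ =\ -\Phi\,G_1(\Phi).
\end{equation}
Up to sign, $g$ is an elementary symmetric function of the $m^k$ elements $\Phi_{\boldsymbol\nu}$. Hence $\tau^{Mm^k}g\in K[[\bt]]$, and by (\ref{eq:sizePhi}) its size is at most $m^k(C^{\ell+1}+\log2)$. Multiplication by $\tau$ does not increase size, so Lemma \ref{lem:zero} applies to $g$ with some $E\le C^{\ell+1}$. If $C_0$ is large enough, it follows that $g(\bq_n)\ne0$. Evaluating (\ref{eq:norm}) at $\bt^{(n)}$ gives $\xi\ne0$.

\emph{Estimates for $\xi$.} By Schwarz's lemma, (\ref{eq:close}) and (\ref{eq:sizePhi}),
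$$\log|\xi|_v\ \le\ C^{\ell+1}+CDd^n-\kappa Hd^n.$$
Since $\beta_i$ is a root of $F(\bq_{n+j_i},T)$, Lemma \ref{lem:escape} gives $h(\beta_i)\le Cd^{n+\ell}$. Recalling that $D=kd^\ell$, we obtain
$$h(\xi)\ \le\ C^{\ell+1}+D\,h(\bq_n)+\sum_{i=1}^kh(\beta_i)\ \le\ C^{\ell+1}+CDd^n.$$
Enlarge $C_0$ so that the terms $C^{\ell+1}$ in these two bounds are at most $d^n$. Liouville's inequality $\log|\xi|_v\ge-[L:\QQ]\,h(\xi)$ now gives
$$\kappa Hd^n\ \le\ C\,[L:K]\,Dd^n.$$
Since $H\ge2^{k/r}D/(2r)$, the proposition follows. \qed

\section{Proof of the main results}
{\bf Proof of Theorem \ref{thm:degree}.} By Lemma \ref{lem:reduce}, we may assume that $K$ is a number field. Take the constants of Proposition \ref{prop:main}, with $j_0$ a positive integer. Put $\varepsilon=1/(2C_0)$ and $\gamma=2^{1/(rj_0)}$.

If $n\ge2C_0$, then $\ell=\lfloor\varepsilon n\rfloor$ satisfies $n\ge C_0(\ell+1)$. List $J$ in increasing order and keep every $j_0$-th element, starting with the first. This gives integers $n+j_1,\ldots,n+j_k$ as in the proposition, with $k\ge\#J/j_0$. The degree is therefore at least $c_0\gamma^{\#J}$. If $n<2C_0$, then $\#J\le1$, and the bound holds once $c\le1/\gamma$. \qed

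\noindent{\bf Proof of Corollary \ref{cor:main}.} For part 1, Lemma \ref{lem:thin} allows us to assume that the thin set is $\Omega_F$. Apply Theorem \ref{thm:degree} with all the $\beta_j$ in $K$. It shows that each interval $[n,(1+\varepsilon)n]$ contains a bounded number of $j$ with $\sigma^j(\bq)\in\Omega_F$. The integers from $1$ to $N$ are covered by $O(\log N)$ such intervals.

Part 2 follows because the points at which $G$ fails to remain irreducible, of the same degree, form a thin set \cite[\S3.3]{Se}. For part 3, note that $T^m-g$ has no root in $K(\bx)$, and apply part 2 to each of its monic irreducible factors.

For part 4, let $J$ consist of all integers in $[N/(1+\varepsilon),N]$. Then $\#J$ grows linearly in $N$, and Theorem \ref{thm:degree} gives the exponential bound. The theorem also shows that an extension of $K$ of degree at most $\deg_TF$ contains $\beta_j$ for only a bounded number of $j\in J$. This gives the last assertion. \qed

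\noindent{\bf Proof of Theorem \ref{thm:plane}.} Embed $K$ in $\mathbb{C}$. Friedland and Milnor \cite{FM} showed that an automorphism of $\bA^2_{\mathbb{C}}$ whose iterates have unbounded degree is conjugate to a composition of maps $(x,y)\mapsto(y,P(y)+bx)$, with $\deg P\ge2$ and $b\ne0$. The conjugating map and the factors are defined over some finitely generated extension $K'$ of $K$. By Lemma \ref{lem:thin}, the set $\Omega$ is still thin over $K'$, and thinness is preserved by automorphisms. Part 2 now follows from Corollary \ref{cor:main}.

Suppose instead that the degrees are bounded. The coordinates of the iterates of $\sigma$ then span a finite-dimensional $\sigma$-stable subspace of $K[x_1,x_2]$. Taking the Zariski closure of the group generated by $\sigma$ on this space gives a commutative linear algebraic group $G$ over $K$, acting faithfully on $\bA^2_K$. Some power $\sigma^a$ generates a dense subgroup of the identity component $G^0$. The orbit of $\bq$ is covered by the images of $G^0(K)$ under the maps
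$$\pi_i:G^0\to\bA^2_K,\qquad \phi\mapsto\phi^2(\sigma^i(\bq)),\qquad 0\le i<2a.$$

If $\pi_i$ is not dominant, its image is thin. If it is dominant, then $\sigma^i(\bq)$ has an open $G^0$-orbit. Its stabiliser fixes this orbit pointwise, by commutativity, and so is trivial. Thus $\dim G^0=2$. A unipotent group with a dense cyclic subgroup has dimension at most $1$, so $G^0$ contains a nontrivial torus. Squaring on $G^0$ therefore has degree at least $2$, and so does $\pi_i$. Hence the orbit is thin. \qed

\section{Examples}
The first example shows what the results say about a simple nonlinear recurrence.

\begin{exam} Define $u_0=u_1=1$ and $u_{n+1}=u_n^2+u_{n-1}$, giving the sequence
$$1,\ 1,\ 2,\ 5,\ 27,\ 734,\ 538783,\ \ldots.$$
For each fixed $m\ge2$, only $O(\log N)$ of the first $N$ terms are $m$-th powers. Moreover, the classes of $u_1,\ldots,u_N$ in $\QQ^{\times}/(\QQ^{\times})^2$ span an $\mathbb{F}_2$-space whose dimension grows linearly in $N$.
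\end{exam}
{\bf Proof.} We have $(u_n,u_{n+1})=\sigma^n(1,1)$ for $\sigma(x,y)=(y,y^2+x)$, and this orbit is infinite. Apply Corollary \ref{cor:main} with $g=x$ and with $F=T^2-x$. \qed

The second example shows that, in dimension three, unbounded degrees are no longer enough.

\begin{exam} The iterates of $\sigma(x,y,z)=(y,y^2+x,4z)$ have degree $2^n$, but the orbit of $(1,1,1)$ is thin in $\QQ^3$.
\end{exam}
{\bf Proof.} The degrees are those of the H\'enon map in the first two coordinates. The last coordinate of each point of the orbit is a square. \qed

\section{Concluding remarks}\label{sec:end}
We know of no case in which the exceptional set of Corollary \ref{cor:main} is infinite. This suggests the following question, which is a higher-dimensional form of the problem in \cite{CJS}.

\begin{quest} Does the forward orbit of a non-periodic point under a H\'enon map meet every thin set in only finitely many points?
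\end{quest}

Our proof does not decide this. The polynomial to which we apply Lemma \ref{lem:zero} may have degree exponential in $\ell$, so we can only compare times whose differences are at most a small multiple of $n$.

One can also ask for a common generalisation of Theorem \ref{thm:plane} and the theorem of Ferretti and Zannier. It would concern Zariski dense orbits of arbitrary automorphisms, and covers ramified along a non-periodic hypersurface. Our argument needs the orbit to approach a fixed point at a rate comparable to its height, a condition which plays the role of a dominant root. An orbit of an automorphism of a projective variety need not have this property, and that case will require another method.

\end{document}
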